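\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\proofpart}[1]{\par\smallskip\noindent(\textit{#1.})\ }
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CH}{\mathcal H}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CZ}{\mathcal Z}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\begin{document}

\title{An elementary isomorphism test for bounded-tree-width graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $n$-vertex graphs of tree width $k$ can be canonized, and hence
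tested for isomorphism, in time $2^{\CO(k\log k)}\poly(n)$. This gives a short
proof of the bound $2^{k\polylog(k)}\poly(n)$ that Grohe, Neuen, Schweitzer,
and Wiebking (ICALP 2018) obtained with the group theoretic methods of Luks and
Babai. It also improves their bound $2^{\CO(k^2\log k)}\poly(n)$ for
canonization.

The proof uses no group theory and no decomposition along clique separators.
Its ingredients are Menger's theorem, the submodularity of separations, and
dynamic programming.
\end{abstract}

\section{Introduction}

Two graphs of small tree width can be compared by dynamic programming, provided
that they are cut into pieces in the same way. Bodlaender~\cite{Bod90} ensured
this by treating every small vertex set as a possible separator, which costs
$n^{\CO(k)}$ time for tree width $k$. Otachi and Schweitzer~\cite{OS14}
observed that it is enough to have an isomorphism-invariant family of sets that
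contains the bags of some tree decomposition. Lokshtanov, Pilipczuk, Pilipczuk,
and Saurabh~\cite{LPPS17} found such a family and obtained the first fpt
algorithm. Their sets have size $\CO(k^4)$, and the running time is
$2^{\CO(k^5\log k)}\poly(n)$. The algorithm also computes a \emph{canonical
form}, that is, an isomorphic copy of the input on the vertex set
$\{1,\dots,n\}$ that is the same for isomorphic inputs.

Grohe, Neuen, Schweitzer, and Wiebking~\cite{GNSW18} brought the time for
isomorphism testing down to $2^{k\polylog(k)}\poly(n)$, and the time for
canonization to $2^{\CO(k^2\log k)}\poly(n)$. They split the graph along clique
separators, decompose the parts further with adhesion $\CO(k^2)$ and bags of
size $2^{\CO(k\log k)}$, and handle the bags with permutation groups. Their
isomorphism test depends on the framework of Luks~\cite{Luk82}, on Babai's
quasipolynomial algorithm~\cite{Bab16}, and on its extension by Grohe, Neuen,
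and Schweitzer~\cite{GNS18}.

Later work has developed the group theoretic side. Schweitzer and
Wiebking~\cite{SW19} gave a general canonization framework based on labeling
cosets. Wiebking~\cite{Wie20} proved the bound $n^{\polylog(k)}$, which is
incomparable with the fpt bounds. A recent preprint of Hajiaghayi and
JafariRaviz~\cite{HJ26} improves the running times of~\cite{Bab16,GNS18}. We
know of no earlier proof of the bound $2^{k\polylog(k)}\poly(n)$ that avoids
this machinery.

\subsection*{Our Results}

We prove the main theorem of~\cite{GNSW18} by elementary means, with a single
logarithm in the exponent.

\begin{theo}\label{theo:iso}
Isomorphism of two $n$-vertex graphs can be decided in time
\[
  2^{\CO(k\log k)}\poly(n),
\]
where $k$ is the smaller of their tree widths.
\end{theo}

The same proof gives canonization.

\begin{theo}\label{theo:canon}
A canonical form of an $n$-vertex graph of tree width $k$, together with an
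isomorphism onto it, can be computed in time $2^{\CO(k\log k)}\poly(n)$.
\end{theo}

Both algorithms are deterministic, and neither needs $k$ as part of its input.

We construct an invariant family of possible bags of size $\CO(k)$, so that we
can afford to try every ordering of every bag. The construction works from the
top down. At a connected set $Z$ with $\CO(k)$ neighbors, it collects small
separators between pairs of these neighbors into a set $W$ of size $\CO(k^3)$.
It then extends $W$ to a set $\ext(W)$ by adding small separators between small
subsets of $W$, and continues with the components of $Z\setminus\ext(W)$.

Two observations drive the proof. First, every component of $G-\ext(W)$ has
$\CO(k)$ neighbors, \emph{however large $W$ is} (Lemma~\ref{lem:narrow}). Since
$\ext$ is monotone, we can build up $W$ one separator at a time and keep all
neighborhoods small on the way. Second, inside a set $U$ disjoint from $W$, the
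separations that define $\ext(W)$ are determined by their behavior on the
neighbors of $U$ (Lemma~\ref{lem:local}). So an ordering of these neighbors
tells us in which order to delete the separators, again one at a time. All
orderings lead to the same set $\ext(W)$ in the end. Hence the cost of trying
them does not multiply along the recursion.

The closest earlier work is~\cite{LPPS17}, as refined in~\cite{GNSW18}. From it
we take the idea of making the tree width approximation of Robertson and
Seymour~\cite{RS95} invariant by adding all extremal minimum separators. We
also take the two kinds of separators and the uncrossing argument of
Lemma~\ref{lem:uncross}. The dynamic program of Lemma~\ref{lem:dp} is a version
of those in~\cite{Bod90,OS14,LPPS17}. Without the requirement of invariance,
supersets like $\ext(W)$ are familiar from protrusion
decompositions~\cite{BFL16}. What we add are the two observations above, the
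way they are combined, and a counting argument that replaces the clique
separator decomposition. All borrowed lemmas are proved below. We assume only
textbook facts about flows and tree decompositions.

\subsection*{Organization of the paper}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:ext} studies the set
$\ext(W)$, and Section~\ref{sec:moves} uses it to construct the invariant
family. Section~\ref{sec:alg} gives the dynamic program and proves both
theorems.

\section{Preliminaries}\label{sec:prelim}

Throughout, $G=(V,E)$ is a simple graph with $n\geq1$ vertices, $k\geq 2$ is an
integer, and
\[
  w:=k+1.
\]
We assume that $G$ has tree width at most $k$ only where we say so.

\paragraph{Graphs}
Vertices may carry colors, given as integers with $\CO(\log n)$ bits, which
isomorphisms must preserve. For $U\subseteq V$, the set $N(U)$ consists of the
vertices outside $U$ with a neighbor in $U$. A \emph{region} is a nonempty set
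$Y\subseteq V$ such that $G[Y]$ is connected. We write $\CC(U)$ for the family
of vertex sets of the components of $G[U]$. Each $Y\in\CC(U)$ satisfies
$N(Y)\subseteq N(U)$.

\paragraph{Separations}
We represent a \emph{separation} as a map $h\colon V\to\{-1,0,1\}$ such that no
edge joins a vertex of value $-1$ to a vertex of value $1$. Its
\emph{separator} is $S(h):=h^{-1}(0)$ and its \emph{order} is $|h|:=|S(h)|$.
Note that $h$ is constant on every region that avoids $S(h)$.

Let $L,R\subseteq V$, not necessarily disjoint. We call $h$ an
\emph{$(L,R)$-separation} if $h\leq0$ on $L$ and $h\geq0$ on $R$. In this case
every region that meets both $L$ and $R$ also meets $S(h)$.

The pointwise minimum $g\wedge h$ and maximum $g\vee h$ of two separations are
separations. At each vertex they take the same two values as $g$ and $h$, so
\begin{equation}\label{eq:mod}
  |g\wedge h|+|g\vee h|=|g|+|h|.
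\end{equation}
By~\eqref{eq:mod}, the $(L,R)$-separations of minimum order are closed under
$\wedge$. We denote the pointwise smallest of them by $h_{L,R}$. It is the
minimum cut closest to $R$, which the Ford--Fulkerson algorithm finds in
polynomial time.

We use Menger's theorem in the following form: the maximum number of pairwise
vertex-disjoint paths from $L$ to $R$ equals the minimum size of a vertex set
that meets all paths from $L$ to $R$.

\paragraph{Tree Decompositions}
A \emph{tree decomposition} of $G$ is a tree whose nodes $t$ carry \emph{bags}
$\beta(t)\subseteq V$, such that every edge lies in a bag and the nodes whose
bags contain any given vertex form a nonempty subtree. The \emph{tree width}
$\tw(G)$ is at most $k$ if there is one whose bags have size at most $w$. Such a
decomposition can be chosen to have at most $n$ nodes (contract edges between
nested bags), or to have maximum degree at most three (split nodes into
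copies). It has two standard properties, see~\cite[Chapter~12]{Die17}.
\begin{enumerate}[label=(T\arabic*)]
\item\label{t:edge} Let $st$ be an edge of the tree, and let $V_s$ and $V_t$ be
  the unions of the bags on its two sides. Then the map that is $0$ on
  $V_s\cap V_t$, is $-1$ on $V_s\setminus V_t$, and is $1$ on
  $V_t\setminus V_s$ is a separation of order at most $w$.
\item\label{t:helly} If every two vertices of a set share a bag, then the whole
  set lies in one bag.
\end{enumerate}

\begin{lem}\label{lem:balanced}
Let $\tw(G)\leq k$ and let $Q\subseteq V$ with $|Q|>4w$. Then there are
$L,R\subseteq Q$ with $|L|=|R|=w+1$ and $|h_{L,R}|\leq w$.
\end{lem}

\begin{proof}
Take a decomposition of maximum degree at most three. By~\ref{t:edge} it
suffices to find an edge $st$ for which both $V_s$ and $V_t$ contain more than
$w$ vertices of $Q$. If there is none, direct every edge away from a side that
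contains at most $w$ vertices of $Q$. Some node has no outgoing edge. Its bag
and at most three such sides cover $Q$, so $|Q|\leq 4w$, a contradiction.
\end{proof}

\paragraph{Isomorphisms}
An object defined from $G$ and some further data is
\emph{isomorphism-invariant} with respect to these if every isomorphism
$G\to G'$ that respects the data maps the object for $G$ to the object for
$G'$. For example, $h_{L,R}$ is isomorphism-invariant with respect to
$(G,L,R)$. The parameter $k$ is held fixed in all such statements.

\section{Extending vertex sets}\label{sec:ext}

\begin{defn}
For $W\subseteq V$ let
\begin{align*}
  \CH(W)&:=\{h_{L,R}\mid L,R\subseteq W,\ |L|=|R|=w+1,\ |h_{L,R}|\leq w\},\\
  \ext(W)&:=W\cup\bigcup_{h\in\CH(W)}S(h).
\end{align*}
\end{defn}

Both objects are isomorphism-invariant with respect to $(G,W)$ and can be found
with at most $|W|^{2w+2}$ flow computations. Moreover, $W\subseteq W'$ implies
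$\ext(W)\subseteq\ext(W')$.

Our first lemma says that deleting separators of $\CH(W)$ never increases the
number of neighbors. It is essentially Lemma~3.2 of~\cite{LPPS17}.

\begin{lem}\label{lem:uncross}
Let $U\subseteq V\setminus W$ and $h_1,\dots,h_m\in\CH(W)$. Then every
$Y\in\CC\big(U\setminus\bigcup_{i}S(h_i)\big)$ satisfies $|N(Y)|\leq|N(U)|$.
\end{lem}

\begin{proof}
The case $m=0$ is clear. By deleting one separator at a time, and passing each
time to the component that contains $Y$, we may assume $m=1$. Let
$h:=h_1=h_{L,R}$ with $L,R\subseteq W$. We only use that $h$ has minimum order,
so by symmetry we may assume that $h=-1$ on $Y$.

Let $g$ be the separation that is $-1$ on $U$, is $0$ on $N(U)$, and is $1$
elsewhere. As $R\cap U=\emptyset$, we have $g\geq0$ on $R$, and so $g\wedge h$
is an $(L,R)$-separation. Thus $|g\wedge h|\geq|h|$, and \eqref{eq:mod} gives
$|g\vee h|\leq|g|=|N(U)|$.

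The separation $g\vee h$ is $-1$ on $Y$, so it is at most $0$ on $N(Y)$. It is
also at least $0$ there, because each vertex of $N(Y)$ lies outside $U$ or in
$S(h)$. Hence $N(Y)\subseteq S(g\vee h)$.
\end{proof}

Call a region $Y$ \emph{narrow} if $|N(Y)|\leq4w$. The next lemma puts no
restriction on the size of $W$.

\begin{lem}\label{lem:narrow}
If $\tw(G)\leq k$ and $W\subseteq V$, then every
$Y\in\CC(V\setminus\ext(W))$ is narrow.
\end{lem}

\begin{proof}
We apply Menger's theorem to $N(Y)$ and $W$ in the graph $G-Y$.

Suppose that there are $4w+1$ disjoint paths from $N(Y)$ to $W$, and let
$Q\subseteq W$ be the set of their last vertices. Choose $L,R\subseteq Q$ as in
Lemma~\ref{lem:balanced}. Then $h_{L,R}\in\CH(W)$, so $S(h_{L,R})$ avoids $Y$.
Since it has at most $w$ vertices, it also avoids one of the $w+1$ paths that
end in $L$ and one of the $w+1$ paths that end in $R$. These two paths together
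with $Y$ form a region that meets $L$ and $R$ but not $S(h_{L,R})$. This is
impossible.

So some set $X\subseteq V\setminus Y$ with $|X|\leq4w$ meets all paths from
$N(Y)$ to $W$ in $G-Y$. Let $U\in\CC(V\setminus X)$ contain $Y$. Then
$U\cap W=\emptyset$, since a path from $Y$ to $W$ meets $X$ after its last
vertex in $Y$. Therefore $Y$ is a member of
$\CC\big(U\setminus\bigcup_{h\in\CH(W)}S(h)\big)$, and Lemma~\ref{lem:uncross}
gives $|N(Y)|\leq|N(U)|\leq|X|\leq4w$.
\end{proof}

The last lemma of this section will let us sort the separations in $\CH(W)$
without ordering~$W$.

\begin{lem}\label{lem:local}
Let $U\subseteq V\setminus W$. If $h,h'\in\CH(W)$ agree on $N(U)$, then they
agree on $U$.
\end{lem}

\begin{proof}
Let $h=h_{L,R}$ and $h'=h_{L',R'}$ with $L,R,L',R'\subseteq W$. Exchange their
values on $U$: let $g$ equal $h'$ on $U$ and $h$ elsewhere, and let $g'$ equal
$h$ on $U$ and $h'$ elsewhere. Every edge lies within $U\cup N(U)$, where
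$g=h'$, or within $V\setminus U$, where $g=h$. So $g$ is a separation, and it
is an $(L,R)$-separation because $g=h$ on $W$. Likewise $g'$ is an
$(L',R')$-separation.

Since $|g|+|g'|=|h|+|h'|$, both $g$ and $g'$ have minimum order. By the choice
of $h_{L,R}$ and $h_{L',R'}$ we get $h\leq g$ and $h'\leq g'$. On $U$ this
reads $h\leq h'$ and $h'\leq h$.
\end{proof}

\section{Decomposing graphs by small moves}\label{sec:moves}

We record each possible bag together with the part of the graph below it.

\begin{defn}
A \emph{move} is a pair $(Y,X)$, where $Y$ is a region and
$\emptyset\neq X\subseteq Y$. Its \emph{width} is $|N(Y)|+|X|$.

Let $\CM$ be a set of moves. A set $U\subseteq V$ is \emph{$\CM$-decomposable}
if for every $Y\in\CC(U)$ there is a move $(Y,X)\in\CM$ such that
$Y\setminus X$ is $\CM$-decomposable. (This is a recursion on $|U|$, and the
empty set is $\CM$-decomposable.)
\end{defn}

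One should think of $N(Y)\cup X$ as a bag and of the members of
$\CC(Y\setminus X)$ as its children. Our goal is a small invariant set $\CM$ of
moves of width $\CO(k)$ such that $V$ is $\CM$-decomposable.

We say that $\CM$ \emph{reduces $U$ to $U'$} if, for every
$\CM'\supseteq\CM$, the set $U$ is $\CM'$-decomposable whenever $U'$ is. This
relation is transitive and survives adding moves to $\CM$. A set is
decomposable exactly if all its components are. Hence, for all
$U,X\subseteq V$:
\begin{enumerate}[label=(M\arabic*)]
\item\label{m:comp} If $\CM$ reduces every $Y\in\CC(U)$ to $Y\setminus X$, then
  it reduces $U$ to $U\setminus X$.
\item\label{m:del} In particular, the set
  $\CD(U,X):=\{(Y,Y\cap X)\mid Y\in\CC(U),\ Y\cap X\neq\emptyset\}$ reduces $U$
  to $U\setminus X$.
\end{enumerate}

We first show how to delete $\ext(W)$ from a region that contains few vertices
of $W$.

\begin{lem}\label{lem:inner}
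Let $Y$ be a narrow region and let $W\subseteq V$ with $|W\cap Y|\leq w$. In
time $(w+|W|)^{\CO(w)}\poly(n)$ one can compute a set $\CM(Y,W)$ of moves of
width at most $6w$ that reduces $Y$ to $Y\setminus\ext(W)$. This set is
isomorphism-invariant with respect to $(G,Y,W)$.
\end{lem}

\begin{proof}
Let $U_0:=Y\setminus W$. Then $N(U_0)\subseteq N(Y)\cup(W\cap Y)$, so
$|N(U_0)|\leq5w$.

Fix an ordering of $N(U_0)$. It turns the restriction of each $h\in\CH(W)$ to
$N(U_0)$ into a word over $\{-1,0,1\}$. List the distinct words that occur in
lexicographic order. By Lemma~\ref{lem:local}, the word of $h$ determines
$S(h)\cap U_0$. So the list yields a sequence $X_1,\dots,X_m$ of subsets of
$U_0$, each of size at most $w$. Put $U_j:=U_{j-1}\setminus X_j$ and take the
moves
\[
  \CD(Y,W)\cup\CD(U_0,X_1)\cup\dots\cup\CD(U_{m-1},X_m).
\]
Let $\CM(Y,W)$ be the union of these sets over all orderings of $N(U_0)$.

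\proofpart{Correctness}
By~\ref{m:del}, the moves for any one ordering reduce $Y$ to $U_0$, then to
$U_1$, and so on down to $U_m=Y\setminus\ext(W)$. A move in $\CD(Y,W)$ has
width at most $5w$. By Lemma~\ref{lem:uncross}, every member of $\CC(U_{j-1})$
has at most $|N(U_0)|\leq5w$ neighbors, so the other moves have width at most
$6w$. The ordering is the only choice made, and all orderings are used. Hence
$\CM(Y,W)$ is isomorphism-invariant.

\proofpart{Running time}
There are at most $(5w)!$ orderings, and $m\leq|\CH(W)|\leq|W|^{2w+2}$.
\end{proof}

Next we choose a set $W$ for a region $Z$. Call an ordered pair $(x,y)$ of
distinct vertices of $N(Z)$ \emph{separable} if $|h_{N(x),N(y)}|\leq w$, and
write $S_{x,y}$ for the separator of $h_{N(x),N(y)}$. We say that $Z$ is
\emph{stuck} if $N(Z)$ contains no separable pair. If $Z$ is not stuck, we
define
\[
  W_Z:=N(Z)\cup\bigcup_{(x,y)}S_{x,y}
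  \qquad\text{and}\qquad
  Z^-:=Z\setminus\ext(W_Z),
\]
where $(x,y)$ ranges over the separable pairs in $N(Z)$. The region $Z$ meets
both $N(x)$ and $N(y)$, so it meets $S_{x,y}$. Thus $Z^-$ is a proper subset
of $Z$.

\begin{lem}\label{lem:outer}
Let $Z$ be a narrow region that is not stuck. In time
$2^{\CO(k\log k)}\poly(n)$ one can compute $Z^-$ and a set $\CM(Z)$ of moves of
width at most $6w$, both isomorphism-invariant with respect to $(G,Z)$. If
$\tw(G)\leq k$, then $\CM(Z)$ reduces $Z$ to $Z^-$, and all members of
$\CC(Z^-)$ are narrow.
\end{lem}

\begin{proof}
Fix an ordering of $N(Z)$. List the separable pairs lexicographically, and let
$S_1,\dots,S_m$ be their separators. Put $W_0:=N(Z)$ and $Z_0:=Z$, and for
$1\leq i\leq m$ put
\[
  W_i:=W_{i-1}\cup S_i,\qquad Z_i:=Z\setminus\ext(W_i).
\]
Then $Z_m=Z^-$, whatever the ordering. Since $Z_{i-1}$ avoids $W_{i-1}$, every
$Y\in\CC(Z_{i-1})$ satisfies $|W_i\cap Y|\leq|S_i|\leq w$. So we may define
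$\CM(Z)$ as the union of the sets $\CM(Y,W_i)$ from Lemma~\ref{lem:inner}, over
all orderings of $N(Z)$, all $1\leq i\leq m$, and all narrow
$Y\in\CC(Z_{i-1})$. This set is isomorphism-invariant because all orderings
are used.

\proofpart{Correctness}
Suppose that $\tw(G)\leq k$, and fix one ordering. For $i\geq1$ we have
$N(Z)\subseteq\ext(W_i)$, so $\CC(Z_i)\subseteq\CC(V\setminus\ext(W_i))$. By
Lemma~\ref{lem:narrow}, all members of $\CC(Z_i)$ are narrow. This also holds
for $\CC(Z_0)=\{Z\}$. Hence $\CM(Z)$ reduces every $Y\in\CC(Z_{i-1})$ to
$Y\setminus\ext(W_i)$. By~\ref{m:comp} it reduces $Z_{i-1}$ to
$Z_{i-1}\setminus\ext(W_i)$, and this set is $Z_i$ because $\ext$ is monotone.
So $\CM(Z)$ reduces $Z$ to $Z_m=Z^-$.

\proofpart{Running time}
We have $m\leq16w^2$ and $|W_i|\leq4w+16w^3$. So there are at most
$(4w)!\cdot16w^2\cdot n$ applications of Lemma~\ref{lem:inner}, each of which
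takes time $w^{\CO(w)}\poly(n)$.
\end{proof}

At a stuck region we try every vertex. We can afford this because there are few
stuck regions in the entire graph. They take the place of the clique separators
of the improved graph in~\cite{LPPS17,GNSW18}.

\begin{lem}\label{lem:stuck}
Let $\tw(G)\leq k$. Then every stuck region $Z$ satisfies $|N(Z)|\leq w$, and
there are at most $2^wn^2$ pairs $(Z,v)$ with $Z$ stuck and $v\in Z$.
\end{lem}

\begin{proof}
Fix a tree decomposition with at most $n$ bags, each of size at most $w$.
Suppose that $x,y\in N(Z)$ share no bag. Then some edge $st$ of the tree has
$x\in V_s\setminus V_t$ and $y\in V_t\setminus V_s$. The separation
in~\ref{t:edge} is then an $(N(x),N(y))$-separation, so $(x,y)$ is separable.

By~\ref{t:helly}, the neighborhood of a stuck region is therefore a subset of a
bag. There are at most $2^wn$ such subsets, and $Z$ is the component of
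$G-N(Z)$ that contains $v$.
\end{proof}

\begin{theo}\label{theo:moves}
Given $G$ and $k$, one can compute in time $2^{\CO(k\log k)}\poly(n)$ a set
$\CM_k(G)$ of moves of width at most $6w$ that is isomorphism-invariant with
respect to $G$. If $\tw(G)\leq k$, then $V$ is $\CM_k(G)$-decomposable.
\end{theo}

\begin{proof}
The \emph{successors} of a stuck region $Z$ are the members of
$\CC(Z\setminus\{v\})$ for all $v\in Z$. The \emph{successors} of any other
region $Z$ are the members of $\CC(Z^-)$. Let $\CZ$ be the smallest family that
contains $\CC(V)$ and contains all narrow successors of each of its members.
All members of $\CZ$ are narrow.

If $|\CZ|>2^{w+1}n^3$, we set $\CM_k(G):=\emptyset$. Otherwise $\CM_k(G)$
consists of the moves $(Z,\{v\})$ for all stuck $Z\in\CZ$ and all $v\in Z$,
together with the moves in $\CM(Z)$ for all other $Z\in\CZ$. The width bound
and the invariance follow from Lemma~\ref{lem:outer}.

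\proofpart{Correctness}
Suppose that $\tw(G)\leq k$. We first bound $|\CZ|$. The members of $\CC(V)$
have no neighbors and are stuck. So every other member of $\CZ$ arises, for
some stuck $Z$ and some $v\in Z$, from a member of $\CC(Z\setminus\{v\})$ by
zero or more successor steps at regions that are not stuck. The successors of a
region that is not stuck are pairwise disjoint proper subsets of it. Hence, for
fixed $(Z,v)$, any two regions that arise in this way are disjoint or nested,
and there are at most $2n-1$ of them. Lemma~\ref{lem:stuck} now gives
\[
  |\CZ|\leq n+2^wn^2(2n-1)\leq2^{w+1}n^3.
\]

We show by induction on $|Z|$ that every $Z\in\CZ$ is $\CM_k(G)$-decomposable.
If $Z$ is stuck, pick any $v\in Z$. By Lemma~\ref{lem:stuck}, the members of
$\CC(Z\setminus\{v\})$ have at most $w+1$ neighbors. They therefore lie in
$\CZ$ and are decomposable, and the move $(Z,\{v\})$ shows that $Z$ is
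decomposable. If $Z$ is not stuck, then $\CC(Z^-)\subseteq\CZ$ by
Lemma~\ref{lem:outer}. So $Z^-$ is decomposable, and $\CM(Z)$ reduces $Z$ to
$Z^-$. Since $\CC(V)\subseteq\CZ$, it follows that $V$ is decomposable.

\proofpart{Running time}
We generate $\CZ$ by a search from $\CC(V)$ and stop as soon as more than
$2^{w+1}n^3$ distinct regions have been found. By Lemma~\ref{lem:outer}, each
region is processed in time $2^{\CO(k\log k)}\poly(n)$.
\end{proof}

\section{The isomorphism and canonization algorithm}\label{sec:alg}

For a sequence $\bar u$ of distinct vertices, let $A(\bar u)$ be the adjacency
matrix of the subgraph they induce, with rows and columns in the order $\bar u$
and with the vertex colors on the diagonal. We compare matrices, and also sets
of integers, first by size and then lexicographically.

\begin{lem}\label{lem:dp}
Let $\CM$ be a set of moves of width at most $b$. In time
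$b!\cdot\poly(n+|\CM|)$ one can decide whether $V$ is $\CM$-decomposable and,
if it is, compute an ordering $\bar v$ of $V$ such that $A(\bar v)$ depends
only on the isomorphism type of $(G,\CM)$.
\end{lem}

\begin{proof}
We go through the regions $Y$ that occur in moves, in order of increasing size,
and decide from the definition whether $Y$ is decomposable. No other region is
decomposable, so this also decides whether $V$ is. For every decomposable $Y$
and every ordering $\bar s$ of $N(Y)$ we compute an ordering
$\lambda(Y,\bar s)$ of $Y$ such that the matrix
\[
  c(Y,\bar s):=A\big(\bar s\,\lambda(Y,\bar s)\big)
\]
depends only on the isomorphism type of $(G,\CM,Y,\bar s)$.

The basic step is as follows. Let $U$ be a decomposable set whose components
have been processed. Let $\bar u$ be a sequence of distinct vertices outside
$U$ that includes $N(U)$. For $Y'\in\CC(U)$, let $\bar s'$ be the subsequence
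of $\bar u$ formed by $N(Y')$, and let $I$ be the set of its positions in
$\bar u$. The \emph{key} of $Y'$ is the pair $(I,c(Y',\bar s'))$. Sort $\CC(U)$
by keys, breaking ties arbitrarily. Concatenate the sequences
$\lambda(Y',\bar s')$ in this order to obtain an ordering $\mu(U,\bar u)$ of
$U$.

Now let $Y$ be decomposable and let $\bar s$ be an ordering of $N(Y)$. Each move
$(Y,X)\in\CM$ with $Y\setminus X$ decomposable, together with each ordering
$\bar x$ of $X$, gives a candidate ordering
\[
  \bar y:=\bar x\,\mu(Y\setminus X,\bar s\bar x)
\]
of $Y$. Let $\lambda(Y,\bar s)$ be any candidate that minimizes
$A(\bar s\bar y)$. At the end, if $V$ is decomposable, we output
$\bar v:=\mu(V,\varepsilon)$, where $\varepsilon$ is the empty sequence.

\proofpart{Correctness}
In the basic step, there are no edges between distinct members of $\CC(U)$. The
key of $Y'$ records its colors, its edges, and its edges to $\bar u$. So
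$A(\bar u\,\mu(U,\bar u))$ is determined by $A(\bar u)$ and the multiset of
keys, regardless of how ties are broken. By induction, it depends only on the
isomorphism type of $(G,\CM,U,\bar u)$. An isomorphism between two tuples
$(G,\CM,Y,\bar s)$ matches up their choices of $(X,\bar x)$, and matching
choices yield equal matrices. Hence the minima $c(Y,\bar s)$ are equal. The
claim for $\bar v$ is the case $U=V$ of the basic step.

\proofpart{Running time}
For each move $(Y,X)$ there are $|N(Y)|!\cdot|X|!\leq b!$ pairs
$(\bar s,\bar x)$. Each needs one basic step, which takes polynomial time.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{theo:iso} and~\ref{theo:canon}]
For $k\geq2$, apply Lemma~\ref{lem:dp} with $b=6w$ to the set $\CM_k(G)$ from
Theorem~\ref{theo:moves}. This takes time $2^{\CO(k\log k)}\poly(n)$ on every
graph $G$. Say that $G$ is \emph{accepted at $k$} if $V$ is
$\CM_k(G)$-decomposable, and in this case let $A_k(G):=A(\bar v)$ be the
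resulting matrix. Since $\CM_k(G)$ is isomorphism-invariant, both acceptance
and $A_k(G)$ depend only on $k$ and the isomorphism type of $G$. Moreover, $G$
is accepted at every $k\geq\max\{2,\tw(G)\}$.

To canonize $G$, try $k=2,3,\dots$ until $G$ is accepted. Output the graph with
matrix $A_k(G)$ and the isomorphism given by $\bar v$.

To compare $G_1$ and $G_2$, try $k=2,3,\dots$ on both graphs until at least one
of them is accepted. This happens at the latest for
$k=\max\{2,\min\{\tw(G_1),\tw(G_2)\}\}$. The graphs are isomorphic if and only
if both are accepted at this value of $k$ and $A_k(G_1)=A_k(G_2)$.
\end{proof}

\begin{rem}
The algorithms of~\cite{GNSW18} return the set of all isomorphisms, or of all
canonical labelings, as a coset of the automorphism group. We obtain these
within our time bound by the usual reduction~\cite{Mat79}. Let
$V=\{v_1,\dots,v_n\}$. For all $i\leq j$, mark $v_1,\dots,v_{i-1},v_i$ in one
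copy of $G$ and $v_1,\dots,v_{i-1},v_j$ in another copy by $i$ additional
colors. This does not change the tree width. By Theorem~\ref{theo:canon} we
find an automorphism that fixes $v_1,\dots,v_{i-1}$ and maps $v_i$ to $v_j$,
whenever one exists. These at most $n^2$ automorphisms generate the
automorphism group of $G$.
\end{rem}

\end{document}
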